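\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\jump}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\title[Nonlocal interface flows with triple junctions]{Well-posedness and stability results for Stokes, Muskat, and Mullins--Sekerka flows with triple junctions}
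\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider planar networks of interfaces that meet at triple junctions and are moved by surface tension through a bulk field. Three models are treated: the quasistationary Stokes flow, the Muskat (Hele-Shaw) flow, and the Mullins--Sekerka flow, with any number of phases and arbitrary viscosities and junction angles. Each model is first reduced to a nonlocal evolution equation for the tangent angle. We then show that this equation is quasilinear and parabolic in a scale of spaces adapted to Young's law, without computing the corner singularities of the bulk fields. It follows that every network of class $H^s$, $s>3/2$, which obeys Young's law generates a unique solution, and that the interfaces become real-analytic. We also obtain a continuation criterion, and we prove that all standard double bubbles are exponentially stable.
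\end{abstract}

\maketitle

\section{Introduction and the main results}\label{S1}

This paper concerns a network $\Gamma(t)$ of curves which divides a bounded smooth domain $\Omega\subset\R^2$ into phases $\Omega_1(t),\dots,\Omega_N(t)$. Its normal velocity $V$ is determined by one of three systems. The first is the quasistationary Stokes flow
\begin{equation}\tag{S}\label{PS}
\left\{\begin{array}{ll}
\dv(2\mu\nabla^{\rm s}u-pI)=0,\quad \dv u=0&\text{in $\Omega\setminus\Gamma$},\\[.5ex]
\jump{u}=0,\quad \jump{pI-2\mu\nabla^{\rm s}u}\nu=f\nu,\quad V=u\cdot\nu&\text{on $\Gamma$},
\end{array}\right.
\end{equation}
with $u=0$ on $\p\Omega$. The second is the Muskat flow, governed by Darcy's law,
\begin{equation}\tag{D}\label{PD}
\left\{\begin{array}{ll}
\mu u=-\nabla p,\quad \dv u=0&\text{in $\Omega\setminus\Gamma$},\\[.5ex]
\jump{u}\cdot\nu=0,\quad\jump{p}=f,\quad V=u\cdot\nu&\text{on $\Gamma$}.
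\end{array}\right.
\end{equation}
The third is the multiphase Mullins--Sekerka flow for the chemical potentials $w_1,\dots,w_N$,
\begin{equation}\tag{M}\label{PM}
\left\{\begin{array}{ll}
\Delta w_j=0&\text{in $\Omega\setminus\Gamma$},\\[.5ex]
\jump{w_j}=0,\quad w_+-w_-=f,\quad \jump{\p_\nu w_j}=-V\jump{{\bf 1}_{\Omega_j}}&\text{on $\Gamma$}.
\end{array}\right.
\end{equation}
In \eqref{PD} and \eqref{PM} we impose homogeneous Neumann conditions on $\p\Omega$.

The network consists of $m$ arcs $\Gamma_e=X_e([0,1])\subset\Omega$, where the $X_e$ are ${\rm C}^1$-embeddings. The arcs meet only at end points, and each end point is a \emph{junction} of exactly three arcs. Each phase is a union of components of $\Omega\setminus\Gamma$, and each arc separates two different phases. Identifying $\R^2$ with $\mathbb C$, we write
\[
\ell=|X'|,\qquad \tau=X'/\ell=e^{i\theta},\qquad \nu=i\tau,\qquad \kappa=\theta'/\ell .
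\]
On a given arc, $+$ is the index of the phase into which $\nu$ points, $-$ is the index of the other adjacent phase, and $\jump{\cdot}$ is the trace from $\Omega_+$ minus the trace from $\Omega_-$. The symbol $\nabla^{\rm s}$ stands for the symmetric gradient. The viscosity $\mu>0$ and the density $\rho$ are constant in each phase, and the surface tension $\sigma$ is a constant $\sigma_e>0$ on each arc. With $g\geq0$ denoting gravity and $X^2$ the height, the driving force is
\[
f=\sigma\kappa+g\jump{\rho}X^2 .
\]
At each junction $P$ we require Young's law
\begin{equation}\label{Y}
\sum_{e\sim P}o_e\sigma_e\tau_e=0,\qquad\text{the three vectors $\tau_e$ not being parallel.}
\end{equation}
Here $o_e=1$ if $\Gamma_e$ starts at $P$, and $o_e=-1$ if it ends there.

These systems describe compound drops and foams, three or more fluids in a porous medium or a Hele-Shaw cell, and the coarsening of multicomponent alloys. The earlier results that bear on our problem fall into four groups.
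\begin{itemize}
\item[$(i)$] {\bf Interfaces without junctions:} Here well-posedness is well understood. See \cite{ES97} for Hele-Shaw and Mullins--Sekerka flows, \cite{MP22} for Stokes flow, and \cite{M18,CHN26} for the Muskat problem with surface tension. The multiphase Muskat problems in \cite{BM22,W26} involve layered fluids with disjoint interfaces.
\item[$(ii)$] {\bf Junctions with a local law of motion:} Networks moving by curvature or by surface diffusion were constructed in \cite{BR93,GN00}. The stability of planar double bubbles under surface diffusion is proved in \cite{AAG21}. No bulk field is present in these problems.
\item[$(iii)$] {\bf Contact with a fixed wall:} We mention \cite{ARW21} for the Mullins--Sekerka flow with a right contact angle, \cite{KM15} for one-phase Darcy flow with a small angle, and \cite{GT18,GTY26} for a single viscous fluid.
\item[$(iv)$] {\bf Junctions with a bulk field:} System \eqref{PM} was derived in 1998 by Bronsard, Garcke, and Stoth \cite{BGS98}, who obtained weak solutions conditionally on the convergence of the energies in a time discretization. Numerical schemes for \eqref{PM} and for viscous flows with junctions are developed in \cite{EGN24,GNZ}.
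\end{itemize}
To the best of our knowledge, local existence and uniqueness of solutions with a triple junction has remained open for each of \eqref{PS}, \eqref{PD}, and \eqref{PM}. We settle this problem in the plane.

Our starting point is the treatment of the periodic Muskat problem by A.-V.~Matioc and B.-V.~Matioc \cite{MM}. It rests on two observations. (I) An interface equation which is nonlinear in the highest derivative may still be quasilinear, because one of the factors is a drift coefficient that is controlled by every $H^s$-norm with $s>3/2$. (II) The sum of this drift and the dissipative part generates an analytic semigroup. Amann's theory \cite{Am93} then gives well-posedness, a continuation criterion, and smoothing.

Two new obstacles appear at a junction. Firstly, no Fourier multiplier approximates the operator there, and the bulk fields have singularities whose exponents depend on the angles and the viscosities. We prove (II) in the energy space, where these exponents play no role. For \eqref{PS} that space is exactly critical, and we move slightly beyond it with \v{S}ne\u{\i}berg's theorem. Secondly, in \eqref{PD} and \eqref{PM} a normal velocity of finite energy has no value at the junction, although the junction velocity enters the equation. We overcome this by extending Amann's theorem, see Theorem~\ref{T:A}.

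Several other ideas are borrowed. The tangent angle is used as unknown in \cite{HLS94}. Fractional regularity for equations with discontinuous coefficients was obtained by perturbation in \cite{J99}. The parameter trick is due to Angenent \cite{An90}, and its localized form to Escher, Pr\"uss, and Simonett \cite{EPS03}. The reduction to circular arcs in Section~\ref{S5} is classical, cf.~\cite{F93}, and the convergence argument there follows the scheme of {\L}ojasiewicz and Simon.

To state the results, let $H^q:=H^q((0,1))^m$, for scalar or vector-valued functions. We fix the parametrization of each arc by requiring that
\begin{equation}\label{gauge}
\ell_e=\exp(b_e\psi)\quad\text{for some $b_e\in\R$,}\qquad \psi(x):=x^2(1-x)^2 .
\end{equation}
The length of the arc determines $b_e$ uniquely. A network is \emph{regular} if it satisfies \eqref{Y} and $X\in H^s$ for some $s>3/2$. The incidence relations between phases, arcs, and junctions are kept fixed throughout. A \emph{solution} on $[0,T_+)$ is a family of regular networks with two properties:
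\begin{itemize}
\item for each $T<T_+$ there is $s>3/2$ such that $X\in{\rm C}([0,T],H^s)\cap{\rm C}^1((0,T],H^{s-1})$;
\item for each $t>0$ the bulk problem, with $V=\p_tX\cdot\nu$, has a solution of finite energy in the sense of \eqref{WS} or \eqref{WD} below.
\end{itemize}
Finally, we regard $X$ as a map on the graph obtained by gluing $m$ unit intervals. With ${\rm d}$ denoting the path distance on this graph, truncated at $1$, we set
\[
\mathfrak d(X):=\frac1{\dist(\Gamma,\p\Omega)}+\sup_{x\neq y}\frac{{\rm d}(x,y)}{|X(x)-X(y)|}.
\]
This quantity blows up when an arc shrinks to a point, or when the network touches itself or the wall.

\begin{thm}\label{MT1}
Consider any of the problems \eqref{PS}, \eqref{PD}, \eqref{PM}, and let $X_0$ be a regular network.
\begin{itemize}
\item[$(i)$] {\bf Well-posedness:} There is a unique maximal solution $X$, defined on $[0,T_+)$, with $X(0)=X_0$. Moreover, there is $s_0=s_0(X_0)>3/2$ with the following property. If $s\in(3/2,s_0)$ and $X_0\in H^s$, then the solutions starting from regular networks $H^s$-close to $X_0$ exist on a common interval $[0,T]$, and they depend Lipschitz continuously on their data in ${\rm C}([0,T],H^s)$. For \eqref{PD} and \eqref{PM} one can take $s_0=5/2$, and $X\in{\rm C}((0,T_+),H^{5/2})$.
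\item[$(ii)$] {\bf Continuation criterion:} If $T_+<\infty$, then for every $s>3/2$
\[
\|X(t)\|_{H^s}+\mathfrak d(X(t))\to\infty\qquad\text{as $t\to T_+$.}
\]
\item[$(iii)$] {\bf Smoothing:} Each $X_e$ is real-analytic in $(0,T_+)\times(0,1)$, and the positions of the junctions are real-analytic in $(0,T_+)$.
\end{itemize}
\end{thm}

\begin{rem}
\begin{itemize}
\item[$(i)$] The exponent $3/2$ is the scaling critical one for all three problems. Apart from \eqref{Y}, no compatibility or smallness condition is imposed.
\item[$(ii)$] For \eqref{PS} the number $s_0$ is not explicit. We do not treat contact with $\p\Omega$, data that violate \eqref{Y}, or clusters in three dimensions.
\end{itemize}
\end{rem}

A \emph{standard double bubble} is a regular network formed by three circular arcs (one may be a segment) which join the same two junctions. The two enclosed areas are arbitrary, and the three surface tensions need not be equal.

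\begin{thm}[Exponential stability]\label{MT2}
Consider any of the three problems with $g=0$. Let $X^*$ be a standard double bubble in $\Omega$, and let $s\in(3/2,s_0(X^*))$. There are $\delta,c,C>0$ with the following property. If $X_0$ is regular and $\|X_0-X^*\|_{H^s}<\delta$, then $T_+=\infty$ and
\[
\|X(t)-X^\infty\|_{H^s}\leq Ce^{-ct},\qquad t\geq0,
\]
where $X^\infty$ is a standard double bubble enclosing the same areas as $X_0$.
\end{thm}

\section{The bulk problems and an equivalent formulation}\label{S2}

We call the components of $\Omega\setminus\Gamma$ \emph{cells}. By \eqref{Y}, the three sectors at a junction have angles in $(0,\pi)$, and they belong to three different phases. Hence the cells are Lipschitz domains, and two cells of the same phase have disjoint closures.

A solution of finite energy to \eqref{PS} is a pair $(u,p)\in H^1_0(\Omega)^2\times L_2(\Omega)$ with $\dv u=0$, $V=u\cdot\nu$, and
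\begin{equation}\label{WS}
\int_\Omega \big(2\mu\nabla^{\rm s}u:\nabla^{\rm s}v-p\dv v\big)=\int_\Gamma f\nu\cdot v\,dS\qquad\text{for all $v\in H^1_0(\Omega)^2$.}
\end{equation}
The last integral is the pairing of $H^{s-2}$ with $H^{2-s}$ for some $s\in(3/2,2)$. For \eqref{PD} and \eqref{PM} we set, respectively,
\begin{align*}
\W&:=\prod_jH^1(\Omega_j),&\mathfrak a(w,v)&:=\sum_j\int_{\Omega_j}\mu^{-1}\nabla w_j\cdot\nabla v_j,\\
\W&:=H^1(\Omega)^N,&\mathfrak a(w,v)&:=\sum_j\int_{\Omega}\nabla w_j\cdot\nabla v_j .
\end{align*}
With $w_j=p|_{\Omega_j}$ in \eqref{PD}, both problems ask for $w\in\W$ such that
\begin{equation}\label{WD}
w_+-w_-=f,\qquad \mathfrak a(w,v)=\int_\Gamma V(v_+-v_-)\,dS\quad\text{for all $v\in\W$.}
\end{equation}

We next introduce two scales of spaces. Equip $L_2:=H^0$ with the scalar product $\langle h,k\rangle:=\sum_e\sigma_e\int_0^1h_e\overline{k_e}\,dx$, and consider the junction conditions
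\begin{equation}\label{JC}
\text{(C)}\quad\text{$h_e(P)$ is the same for all $e\sim P$},\qquad\qquad\text{(K)}\quad\sum_{e\sim P}o_e\sigma_eh_e(P)=0 .
\end{equation}
Let $D:=\p_x$, defined on the functions in $H^1$ which satisfy (C). Its adjoint is $D^*=-\p_x$, defined on the functions in $H^1$ which satisfy (K). For $q\in\R$ we denote by $\cX_q$ and $\cY_q$ the Hilbert spaces with the norms
\[
\|h\|_{\cX_q}:=\|(1+D^*D)^{q/2}h\|_{L_2},\qquad \|h\|_{\cY_q}:=\|(1+DD^*)^{q/2}h\|_{L_2}.
\]
They form complex interpolation scales, and $\cX_{-q}$, $\cY_{-q}$ are the duals of $\cX_q$, $\cY_q$. Angles will lie in the first scale, and curvatures and normal velocities in the second.

The singular value decomposition of $D$ shows that $D\in\kL(\cX_q,\cY_{q-1})$ and $D^*\in\kL(\cY_q,\cX_{q-1})$. It also shows that, for $h$ in any space of the respective scale,
\begin{equation}\label{reg}
Dh\in\cY_{q-1}\ \Longrightarrow\ h\in\cX_q,\qquad\qquad D^*h\in\cX_{q-1}\ \Longrightarrow\ h\in\cY_q .
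\end{equation}
Near a junction, a constant linear change of the three components turns (C) or (K) into Dirichlet conditions for some of them. By \cite[Chapter 1, Section 11]{LM} and \eqref{reg} we therefore have:
\begin{itemize}
\item $\cX_q=\cY_q=H^q$ for $|q|<1/2$;
\item for $1/2<q<3/2$, the spaces $\cX_q$ and $\cY_q$ are the subspaces of $H^q$ defined by (C) and (K), respectively, and $D$ and $-D^*$ act on them as $\p_x$.
\end{itemize}

\begin{lemma}\label{L:1}
Let $r\in(1/2,1)$.
\begin{itemize}
\item[$(i)$] Multiplication is bounded from $H^r\times H^q$ to $H^q$ for $-1/2<q\leq r$, and from $H^r_0\times\cY_q$ to $\cX_q$ for $|q|\leq r$. A ${\rm C}^2$-function with value $1$ and derivative $0$ at all end points is a multiplier on $\cX_q$ and $\cY_q$ for $|q|\leq2$.
\item[$(ii)$] The map $(n,k)\mapsto n\cdot k$ is bounded from $\cY_r^l\times\cX_q^l$ to $\cY_q$ for $0\leq q\leq r$. If $n$ has no zeros and the three vectors $n_e(P)$ span a plane at each junction, then $k\mapsto n\cdot k$ has a bounded right inverse.
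\item[$(iii)$] For a regular network, $\tr v:=v\circ X$ defines a bounded operator from $H^{q+1/2}(\Omega)$ to $\cX_q$ for $0<q<1$. It maps $H^1_0(\Omega)$ onto $\cX_{1/2}$.
\end{itemize}
\end{lemma}
\begin{proof}
The bounds in $(i)$ and $(ii)$ hold for $q=0$. They hold for the largest value of $q$ because $H^r$ and $H^2$ are algebras and the junction conditions are respected. Interpolation and duality give the other cases.

For the right inverse, choose linear maps $\Pi_P:\R^3\to\R^l$ such that $n_e(P)\cdot\Pi_Ph=h_e$ whenever $h\in\R^3$ satisfies (K). Given a function $h$, let $h(y)\in\R^3$ collect its values at parameter distance $y\leq1/2$ from $P$. On all three arcs put $k^0:=\chi(y)\Pi_Ph(y)$, where $\chi$ is a cutoff function equal to $1$ near $y=0$. Then
\[
k:=k^0+(h-n\cdot k^0)\,n/|n|^2
\]
satisfies $n\cdot k=h$. The map $h\mapsto k$ is bounded on $L_2$ and from $\cY_r$ to $\cX_r^l$, and we interpolate.

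The first claim in $(iii)$ follows for $q\neq1/2$ from the trace theorem in Lipschitz domains, since $v$ is continuous when $q>1/2$. The case $q=1/2$ follows by interpolation. Conversely, restriction to the boundary of a cell $G$, with value zero on $\p\Omega$, maps $\cX_q$ into $H^q(\p G)$ for $q=0,1$, hence also for $q=1/2$. We extend into each cell and glue the extensions.
\end{proof}

We now introduce coordinates. Fix a regular network $X^*$ and a smooth function $\vartheta$ which is constant near the end points and agrees with $\theta^*$ at them. A triangle is determined by its sides. So a network close to $X^*$ satisfies \eqref{Y} exactly when $\varphi:=\theta-\vartheta$ satisfies (C). If there are $J$ junctions, we put
\[
\F_q:=\cX_q\times\R^m\times\R^{2J}.
\]
Let $r\in(1/2,1)$. Each $z=(\varphi,b,P)\in\F_r$ determines $\theta$, $\tau$, $\nu$, and, by \eqref{gauge}, $\ell$. Note that $\nu\in\cY_r^2$. With $P_{e,0}$ and $P_{e,1}$ denoting the junctions at which the arc $e$ starts and ends, we set
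\[
\Delta_e(z):=P_{e,0}-P_{e,1}+\int_0^1\ell_e\tau_e\,dx,\qquad X_e(x):=P_{e,0}+\int_0^x\ell_e\tau_e\,dy-x\Delta_e(z).
\]
The map $z\mapsto X\in H^{1+r}$ is real-analytic, and $X$ satisfies (C). Let $z_*$ be the coordinates of $X^*$. The regular networks near $X^*$ correspond to the points $z$ near $z_*$ with $\Delta(z)=0$.

Given $V\in H^r$, we define the junction velocities
\[
\xi_P:=\Big(\sum_{e\sim P}\nu_e\otimes\nu_e\Big)^{-1}\sum_{e\sim P}V_e\nu_e ,
\]
all functions being evaluated at $P$. If $V\in\cY_r$, then $\xi_P\cdot\nu_e=V_e$ for the three arcs at $P$. We further let $(Q,c)\in H^r\times\R^m$ be the unique solution to
\begin{equation}\label{Q}
Q_e'=\theta_e'V_e+c_e\psi\ell_e,\qquad Q_e(j)=\xi_{P_{e,j}}\cdot\tau_e(j),\quad j=0,1.
\end{equation}
It exists because $\theta'V\in H^{r-1}$ and $\int_0^1\psi\ell_e\,dx>0$. The triple $(Q,c,\xi)$ is linear in $V$ and real-analytic in $z$.

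\begin{prop}[Equivalent formulation]\label{PE}
Let $z\in{\rm C}([0,T],\F_r)\cap{\rm C}^1((0,T],\F_{r-1})$ satisfy $\Delta(z(0))=0$, and let $V(t)\in H^r$ for $t\in(0,T]$. Then $\Delta(z)=0$ and $\p_tX\cdot\nu=V$ on $(0,T]$ if and only if $V(t)\in\cY_r$ and
\begin{equation}\label{EV}
\ell\,\p_t\varphi=V'+Q\theta',\qquad \dot b=c,\qquad \dot P=\xi\qquad\text{on $(0,T]$.}
\end{equation}
\end{prop}
\begin{proof}
Write the increment of a smooth function of $\theta$ as an $H^r$-function times the increment of $\theta$. By Lemma~\ref{L:1}~$(i)$, the chain rule then holds in ${\rm C}([0,T],H^r)\cap{\rm C}^1((0,T],H^{r-1})$. In particular, the regularity assumed for $z$ corresponds to the regularity required of $X$ in Section~\ref{S1}, with $s=1+r$. For each $\widetilde Q\in H^r$ we have
\[
\p_t(\ell\tau)=\dot b\psi\ell\,\tau+\ell\p_t\varphi\,\nu,\qquad (\widetilde Q\tau+V\nu)'=(\widetilde Q'-\theta'V)\tau+(V'+\widetilde Q\theta')\nu .
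\]
Suppose that $\Delta(z)=0$ and $\p_tX=\widetilde Q\tau+V\nu$. This field equals $\dot P$ at the junction $P$, so $V\in\cY_r$ and $\xi=\dot P$. The two displayed expressions coincide. Hence $(\widetilde Q,\dot b)$ solves \eqref{Q}, and \eqref{EV} follows.

Conversely, \eqref{EV} gives $\p_t(\ell\tau)=(Q\tau+V\nu)'$, and $V\in\cY_r$ gives $Q\tau+V\nu=\dot P$ at both end points. Integrating in $x$, we obtain $\p_t\Delta(z)=0$ and $\p_tX=Q\tau+V\nu$.
\end{proof}

\section{The three flows as quasilinear evolution equations}\label{S3}

In this section we express $V$ in terms of $z$ and bring \eqref{EV} into the form \eqref{AF} below. We work in $\cO_r:=\{z\in\F_r:\|z-z_*\|_\infty<\delta\}$, where $\delta>0$ is small.

We first transfer the bulk problems to the network $\Gamma^*$. The map $(X-X^*)\circ(X^*)^{-1}$ is Lipschitz continuous on $\Gamma^*$. Apply Whitney's linear extension operator \cite[Chapter VI, \S2.2]{St} to it, and multiply by a cutoff function in ${\rm C}^\infty_0(\Omega)$ which equals $1$ near $\Gamma^*$. Adding the identity, we obtain a map $\Theta$ with $\Theta\circ X^*=X$ and
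\[
\|\nabla\Theta-I\|_{\mathfrak A}\leq C\|X-X^*\|_{W^1_\infty},\qquad\text{where}\quad\|h\|_{\mathfrak A}:=\sup_{\Omega\setminus\Gamma^*}\big(|h|+\dist(\cdot,\Gamma^*)|\nabla h|\big).
\]
For $z\in\cO_r$ the map $\Theta$ is a bi-Lipschitz homeomorphism of $\Omega$. The coefficients of the forms in \eqref{WS} and \eqref{WD}, pulled back by $\Theta$, are therefore real-analytic functions of $z$ with values in the Banach algebra $\mathfrak A$.

The elements of $\mathfrak A$ are multipliers on $L_2(G)$ for each cell $G$ and, by Hardy's inequality, on $H^1_0(G)$. For $0\leq\e<1/2$ we have $[L_2(G),H^1_0(G)]_\e=H^\e(G)$ and $H^\e(\Omega)=\prod_GH^\e(G)$. Hence, using also duality,
\begin{equation}\label{mult}
\mathfrak A\hookrightarrow\kL(H^\e(\Omega))\qquad\text{for $|\e|<1/2$.}
\end{equation}

Our first lemma concerns the single layer potential of \eqref{PS}. Given a density $k$, let $(u,p)$ solve the pulled-back Stokes system with right-hand side $v\mapsto\langle k,\tr v\rangle$, and set $\bS(z)[k]:=\tr u$.

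\begin{lemma}\label{L:2}
There is $\e_0\in(0,1/2)$ such that $X^*\in H^{3/2+\e_0}$ and, for small $\delta$,
\[
\bS\in{\rm C}^\omega\big(\cO_r,\kL(\cX^2_{\e-1/2},\cX^2_{\e+1/2})\big)\qquad\text{for all $|\e|\leq\e_0$ and $r\in(1/2,1)$.}
\]
\end{lemma}
\begin{proof}
The spaces $Z_\e:=H_0^{1+\e}(\Omega)^2\times\{p\in H^\e(\Omega):\int_\Omega p=0\}$, $|\e|\leq1/4$, form a complex interpolation scale. Let $\nabla_\Theta u:=\nabla u\,(\nabla\Theta)^{-1}$, and define
\[
\mathbb L(z)[u,p](v,q):=\int_\Omega\big(2\mu\nabla^{\rm s}_\Theta u:\nabla^{\rm s}_\Theta v-p\dv_\Theta v-q\dv_\Theta u\big)\det\nabla\Theta .
\]
By \eqref{mult}, $\mathbb L(z)\in\kL(Z_\e,Z_{-\e}')$ depends analytically on $z$, and $\|\mathbb L(z)-\mathbb L(z_*)\|\leq C\delta$. Korn's inequality and the inf-sup condition for the divergence show that $\mathbb L(z_*)$ is invertible for $\e=0$. By Theorem~\ref{T:S} it is uniformly invertible for $|\e|\leq\e_0$, and so is $\mathbb L(z)$ if $\delta$ is small. It remains to compose $\mathbb L(z)^{-1}$ with $\tr$ and its adjoint, using Lemma~\ref{L:1}~$(iii)$.
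\end{proof}

From now on, $d:=1/2$ for \eqref{PS}, and $d:=3/2$ for \eqref{PD} and \eqref{PM}. We write
\[
\ell f/\sigma=D\varphi+k_0(z),\qquad k_0(z):=\vartheta'+g\ell\jump{\rho}X^2/\sigma .
\]
Let $\cK:=\ker D^*\subset\R^m$ be the space of arcwise constant functions which satisfy (K). If $\bar p$ is constant in each cell, then its jumps around a junction add up to zero, that is, $\jump{\bar p}/\sigma\in\cK$. In particular, $k_0(z)\in\cY_1$.

\begin{lemma}\label{L:3}
There is a map $\bM\in{\rm C}^\omega(\cO_r,\kL(\cY_{d-1},\cY_{1-d}))$, whose values are symmetric and nonnegative, with the following properties.
\begin{itemize}
\item[$(i)$] If $\Delta(z)=0$, then the bulk problem has a solution of finite energy with normal velocity $V$ if and only if $\varphi\in\cX_d$ and $V=\bM(z)[D\varphi+k_0(z)]$.
\item[$(ii)$] For all $k\in\cY_{d-1}$ we have $\dist_{\cY_{d-1}}(k,\ell^*\cK)^2\leq C\langle\bM(z_*)k,k\rangle$.
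\item[$(iii)$] For \eqref{PS}, $\bM(z_*)\in\kL(\cY_{\e-1/2},\cY_{\e+1/2})$ whenever $|\e|\leq\e_0$.
\end{itemize}
\end{lemma}
\begin{proof}
For \eqref{PS} let $\bM(z)k:=\nu\cdot\bS(z)[\nu k]$, where $k\mapsto\nu k$ is the adjoint of the map in Lemma~\ref{L:1}~$(ii)$. All claims except $(ii)$ follow from Lemmas~\ref{L:1} and \ref{L:2}.

To prove $(ii)$, let $(u,p)$ be the Stokes flow generated by $\nu^* k$, and let $\bar p$ be the cellwise mean of $p$. Ne\v{c}as' inequality in each cell and Korn's inequality give
\[
\|p-\bar p\|_{L_2}^2\leq C\|u\|_{H^1}^2\leq C\langle\bM(z_*)k,k\rangle .
\]
Given $h\in\cY_{1/2}$, Lemma~\ref{L:1} provides $v\in H^1_0(\Omega)^2$ with $\nu^*\cdot\tr v=h$ and $\|v\|_{H^1}\leq C\|h\|_{\cY_{1/2}}$. Then
\[
\big\langle k-\ell^*\jump{\bar p}/\sigma,h\big\rangle=\int_\Omega\big(2\mu\nabla^{\rm s}u:\nabla^{\rm s}v-(p-\bar p)\dv v\big),
\]
and $(ii)$ follows.

For \eqref{PD} and \eqref{PM} let $\mathbb Jw:=(w_+-w_-)/\sigma$. Apply Lemma~\ref{L:1}~$(ii)$--$(iii)$ with $l=N$ and $n=({\bf e}_+-{\bf e}_-)/\sigma$, where the ${\bf e}_j$ are the unit vectors of $\R^N$. This shows that $\mathbb J:H^1(\Omega)^N\to\cY_{1/2}$ is bounded and onto. The same is true on $\prod_jH^1(\Omega_j)$, since each $w_j$ can be extended to $\Omega$.

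The pulled-back form $\mathfrak a_z$ is coercive modulo the finite dimensional space of locally constant elements of $\W$. Given $k\in\cY_{1/2}$, the Lax--Milgram lemma therefore yields $w\in\W$ with $\mathbb Jw=k/\ell$ and $\mathfrak a_z(w,\cdot)=0$ on $\ker\mathbb J$. Its gradient is unique and depends analytically on $z$. We define $\bM(z)k\in\cY_{-1/2}$ by
\[
\langle\bM(z)k,\ell\,\mathbb Jv\rangle=\mathfrak a_z(w,v),\qquad v\in\W.
\]
Now $(i)$ follows from \eqref{WD} and \eqref{reg}. Since $\langle\bM(z)k,k\rangle=\mathfrak a_z(w,w)$, the estimate $(ii)$ follows from Poincar\'e's inequality.
\end{proof}

We choose the spaces and exponents as follows, with $\E_\alpha:=[\E_0,\E_1]_\alpha$.
\begin{itemize}
\item For \eqref{PS}, fix $\e\in(0,\e_0]$ and $r\in(1/2,1/2+\e)$. Let $\E_0:=\F_{\e-1/2}$, $\E_1:=\F_{\e+1/2}$, $\E_\beta=\F_r$, $\gamma:=0$, and $\gamma':=\beta$.
\item For \eqref{PD} and \eqref{PM}, fix $1/2<r_0<r<3/4$ with $z_*\in\F_r$. Let $\E_0:=\F_{-3/2}$, $\E_1:=\F_{3/2}$, $\E_\beta=\F_r$, $\E_\gamma=\F_{r_0-1}$, and $\E_{\gamma'}=\F_{r-1}$.
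\end{itemize}
In both cases $0\leq\gamma<\gamma'\leq\beta<1$ and $\gamma(1-\gamma)<1-\beta$.

\begin{prop}\label{P:Q}
There are real-analytic maps
\[
\Phi:\cO_r\to\kL(\E_1,\E_0),\qquad\Psi:\cO_r\to\E_0,\qquad B:\cO_r\to\kL(\E_\gamma,\E_{\gamma'})
\]
such that \eqref{EV}, with $V=\bM(z)[D\varphi+k_0(z)]$, reads
\begin{equation}\label{AF}
\dot z=Y+B(z)Y,\qquad Y:=\Phi(z)z+\Psi(z).
\end{equation}
For \eqref{PS} we have $B=0$ and $V\in\cY_r$. For \eqref{PD} and \eqref{PM} we have $Y\in\E_\gamma$ if and only if $V\in\cY_{r_0}$.
\end{prop}
\begin{proof}
The operator $\Phi(z)$ will depend only on the first component $\zeta$ of its argument.

\emph{Problem \eqref{PS}.} Put $U(z):=\bS(z)[\nu(\varphi'+k_0)]$. Then $V=\nu\cdot U$ and $V'=\nu\cdot U'-(\tau\cdot U)\theta'$. The first equation in \eqref{EV} becomes
\[
\p_t\varphi=\ell^{-1}\nu\cdot U'+a(z)\theta',\qquad a(z):=\ell^{-1}(Q-\tau\cdot U).
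\]
The last term is nonlinear in the highest derivative $\varphi'$. As in \cite{MM}, however, its first factor is controlled by a weaker norm. Indeed, Lemma~\ref{L:2} with $r-1/2$ in place of $\e$ gives $U\in{\rm C}^\omega(\cO_r,\cX_r^2)$. Moreover, $\xi_P=U(P)$, so $a$ vanishes at the junctions. Thus
\begin{equation}\label{drift}
a\in{\rm C}^\omega(\cO_r,H^r_0),
\end{equation}
and this holds for every $r\in(1/2,1/2+\e_0]$. By Lemma~\ref{L:1}~$(i)$, the functions $a$ and $\nu$ are multipliers on $H^{\e-1/2}=\cX_{\e-1/2}$. We may therefore take
\begin{align*}
\Phi(z)\zeta&:=\big(\ell^{-1}\nu\cdot(\bS(z)[\nu\zeta'])'+a(z)\zeta',\,0,\,0\big),\\
\Psi(z)&:=\big(\ell^{-1}\nu\cdot(\bS(z)[\nu k_0])'+a(z)\vartheta',\,c,\,\xi\big).
\end{align*}

\emph{Problems \eqref{PD} and \eqref{PM}.} For $V\in\cY_{-1/2}$ let
\[
I(z)V:=\Big(-\ell^{-1}D^*V,\ \Big(\int_0^1\psi V_e\,dx\Big)_e,\ 0\Big)\in\E_0 .
\]
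Set $\Phi(z)\zeta:=I(z)\bM(z)D\zeta$ and $\Psi(z):=I(z)\bM(z)k_0(z)$, so that $Y=I(z)V$. By \eqref{reg}, $Y\in\E_\gamma$ if and only if $V\in\cY_{r_0}$.

Given an arbitrary $Y=(Y_1,Y_2,Y_3)\in\E_\gamma$, let $\widetilde V\in H^{r_0}$ be determined by $\widetilde V'=\ell Y_1$ and $\int_0^1\psi\widetilde V\,dx=Y_2$. Compute $(Q,c,\xi)$ from $\widetilde V$, and put
\[
B(z)Y:=(\ell^{-1}Q\theta',\ c-Y_2,\ \xi).
\]
The function $Q\in H^{r_0}$ is a multiplier on $H^{r-1}$, and $\theta'\in H^{r-1}$. So $B(z)$ maps $\E_\gamma$ into the smaller space $\E_{\gamma'}$. If $Y=I(z)V$, then $\widetilde V=V$, and \eqref{AF} coincides with \eqref{EV}.
\end{proof}

\section{The generator property of the principal part}\label{S4}

Following \cite{Am95}, we write $-A\in\kH(\E_1,\E_0)$ if $A$, with domain $\E_1$, generates a strongly continuous analytic semigroup on $\E_0$. This holds if, for all $\lambda$ in some half-plane $\re\lambda\geq\lambda_*$, the complexified operator $\lambda-A$ is an isomorphism and
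\begin{equation}\label{RES}
|\lambda|\,\|\zeta\|_{\E_0}+\|\zeta\|_{\E_1}\leq C\|(\lambda-A)\zeta\|_{\E_0}.
\end{equation}
The set $\kH(\E_1,\E_0)$ is open, and it is stable under perturbations in $\kL(\E_\alpha,\E_0)$ with $\alpha<1$, see \cite[Section I.1]{Am95}.

\begin{thm}\label{T:1}
We have $-\Phi(z_*)\in\kH(\E_1,\E_0)$. For \eqref{PS} this holds for all $\e\in(0,\e_1]$, where $\e_1\in(0,\e_0]$ depends on $X^*$.
\end{thm}
\begin{proof}
All coefficients are evaluated at $z_*$. We put $a:=0$ for \eqref{PD} and \eqref{PM}, and consider
\[
\bA:=-\ell^{-1}D^*\bM D+aD\in\kL(\cX_d,\cX_{-d}).
\]

\emph{Step 1: The energy space.} Since $\cK$ has finite dimension, Lemma~\ref{L:3}~$(ii)$ implies that $\|k\|^2_{\cY_{d-1}}\leq C\langle\bM k,k\rangle+C\|k\|^2_{\cY_{-1}}$. Hence, for some $c_0>0$,
\[
\langle\bM D\zeta,D\zeta\rangle\geq 2c_0\|\zeta\|^2_{\cX_d}-C\|\zeta\|_{L_2}^2 .
\]
For \eqref{PS} we use \eqref{drift} to write $\ell a=a_1+a_2$, where $a_1$ is smooth with compact support in $(0,1)$ and $a_2$ is as small in $H^r_0$ as we wish. Integration by parts and Lemma~\ref{L:1}~$(i)$ give
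\[
\re\langle\ell aD\zeta,\zeta\rangle\leq-\tfrac12\langle a_1'\zeta,\zeta\rangle+C\|a_2\|_{H^r}\|\zeta\|_{\cX_{1/2}}^2\leq C\|\zeta\|^2_{L_2}+c_0\|\zeta\|_{\cX_{1/2}}^2 .
\]
In all three cases there is thus $\lambda_*\geq1$ such that
\[
\re\langle\ell(\lambda-\bA)\zeta,\zeta\rangle\geq c_0\|\zeta\|_{\cX_d}^2\qquad\text{for $\re\lambda\geq\lambda_*$.}
\]
By the Lax--Milgram lemma, $\lambda-\bA:\cX_d\to\cX_{-d}$ is invertible, with a uniformly bounded inverse. Since $\lambda\zeta=(\lambda-\bA)\zeta+\bA\zeta$, we obtain \eqref{RES} for $\bA$ and the pair $(\cX_d,\cX_{-d})$.

For \eqref{PD} and \eqref{PM} the operator $\Phi(z_*)$ is triangular, with diagonal $(\bA,0,0)$. This proves the theorem in these two cases.

\emph{Step 2: Beyond the energy space.} We turn to \eqref{PS} and set $\Lambda:=(1+D^*D)^{1/2}$. By Lemma~\ref{L:3}~$(iii)$, Lemma~\ref{L:1}~$(i)$, and \eqref{drift} with $r=1/2+\e_0$, the operators
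\[
(\lambda-\bA)(|\lambda|+\Lambda)^{-1},\qquad\re\lambda\geq\lambda_*,
\]
are uniformly bounded on $\cX_{\e-1/2}$ for $|\e|\leq\e_0$. By Step~1 they are uniformly invertible for $\e=0$. Theorem~\ref{T:S} shows that they are uniformly invertible for $|\e|\leq\e_1$, where $\e_1>0$ does not depend on $\lambda$. This is \eqref{RES} for $\bA$ and the pair $(\cX_{\e+1/2},\cX_{\e-1/2})$.

Finally, let $\e\in(0,\e_1]$. The first component of $\Phi(z_*)\zeta$ equals
\[
\bA\zeta+\ell^{-1}\theta'\,\tau\cdot\bS[\nu\zeta'] .
\]
As $\theta'\in H^{\e_0-1/2}$, the second term is bounded from $\cX_{(\e+1)/2}$ to $\cX_{\e-1/2}$. It is therefore a perturbation of lower order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
$(i)$ Take $X^*:=X_0$. Let $s_0:=5/2$ for \eqref{PD} and \eqref{PM}. For \eqref{PS} let $\e:=\e_1$ and $s_0:=3/2+\e_1$. Given $s\in(3/2,s_0)$ with $X_0\in H^s$, choose $r<s-1$ and define $\alpha\in(\beta,1)$ by $\E_\alpha=\F_{s-1}$.

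By Proposition~\ref{P:Q} and Theorem~\ref{T:1}, Theorem~\ref{T:A} applies to \eqref{AF}. If $\Delta(z(0))=0$, then Proposition~\ref{PE} and Lemma~\ref{L:3}~$(i)$ show that the resulting family $X$ is a solution. Its networks are embedded, being images of $\Gamma^*$ under the maps $\Theta$. This proves local existence, the Lipschitz dependence, and, for small times, the $H^{5/2}$-regularity.

For uniqueness, consider a solution which starts at $X_0$ and lies in ${\rm C}([0,T],H^s)\cap{\rm C}^1((0,T],H^{s-1})$, with $s\in(3/2,2)$. For small $T$ its coordinates lie in $\cO_r$ and satisfy \eqref{AF}. We check that they belong to the uniqueness class of Theorem~\ref{T:A}. For \eqref{PS} it suffices to choose $\e\leq\min\{\e_1,s-3/2\}$. For \eqref{PD} and \eqref{PM} we have $z(t)\in\E_1$ for $t>0$, by Lemma~\ref{L:3}~$(i)$. Moreover, $V=\p_tX\cdot\nu$ is continuous in $\cY_{r_0}$, so $Y\in{\rm C}((0,T],\E_\gamma)$. It follows that
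\[
z=(\lambda_*-\Phi(z))^{-1}\big[\lambda_*z+\Psi(z)-Y\big]\in{\rm C}((0,T],\E_1).
\]
Thus two solutions with the same initial value agree for a short time. Repeating the argument at later times, we obtain a unique maximal solution, with the stated regularity on $(0,T_+)$.

$(ii)$ Suppose that $\|X(t_n)\|_{H^s}+\mathfrak d(X(t_n))$ is bounded for some $s>3/2$ and some sequence $t_n\to T_+<\infty$. A subsequence of $X(t_n)$ converges in $H^{s'}$ for all $s'<s$. The bound on $\mathfrak d$ implies that the limit $X^*$ is an embedded network in $\Omega$. The junction angles are constant in time, so $X^*$ is regular. By $(i)$, the solutions starting at $X(t_n)$ exist for a time which is independent of $n$, for $n$ large. This contradicts the maximality of $T_+$.

$(iii)$ Fix $t_1\in(0,T_+)$, take $X^*:=X(t_1)$, and let $t_0<t_1$ be close to $t_1$. With $\chi:=\psi^2$ and $(\lambda_0,\lambda_1)$ near $(1,0)$, consider
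\[
\widetilde X(t,x):=X\big(t_0+\lambda_0t,\ x+y(t)\chi(x)\big),\qquad y(t):=\lambda_1t .
\]
These parametrizations have speed $\ell=(1+y\chi')\exp\big(b\,\psi(x+y\chi)\big)$. This function is real-analytic in $(b,y)$, and it still has value $1$ and derivative $0$ at the end points. All constructions of Sections~\ref{S2} and \ref{S3} can therefore be carried out with this $\ell$, if $\psi\ell$ in \eqref{Q} is replaced by $\p_b\ell$.

By the chain rule, the coordinates $\widetilde z$ of $\widetilde X$ solve the resulting equation \eqref{AF} with two changes: $\Phi$ and $\Psi$ are multiplied by $\lambda_0$, and the first component contains the extra term
\[
\lambda_1\chi(1+y\chi')^{-1}\,\widetilde\theta\,' .
\]
For \eqref{PS} we include this term in the drift. For \eqref{PD} and \eqref{PM} it is a real-analytic function of $\widetilde z\in\E_\beta$ with values in $\E_{\gamma'}$, and we include it in the term $F$ of Theorem~\ref{T:A}. We append the equations $\dot y=\lambda_1$ and $\dot\lambda_0=\dot\lambda_1=0$. At $(\widetilde z,y,\lambda_0,\lambda_1)=(z_*,0,1,0)$ the principal part is unchanged, so Theorem~\ref{T:A} applies to the extended system.

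Composition with $x\mapsto x+y\chi(x)$ is bounded and strongly continuous in $y$ on $\cX_0$, $\cX_2$, $\cY_0$, and $\cY_1$. The same then holds on the intermediate spaces and, by duality, on $H^q$ for $|q|<1/2$. Hence $\widetilde z$ lies in the uniqueness class. It follows that $\widetilde z(t_1-t_0)\in\E_1$ is a real-analytic function of $(\lambda_0,\lambda_1)$ near $(1,0)$.

Taking $\lambda_1=0$, we see that $z$ is real-analytic near $t_1$ with values in $\E_1$. This includes the positions of the junctions. If $x\in(0,1)$, then $\chi(x)\neq0$. So the point at which $X$ is evaluated in $\widetilde X(t_1-t_0,x)$ is an invertible affine function of $(\lambda_0,\lambda_1)$, and $X$ is real-analytic near $(t_1,x)$.
\end{proof}

\section{Stability of double bubbles}\label{S5}

Let $g=0$, and let $X^*$ be a standard double bubble. We orient all three arcs from the junction $P_0$ to the junction $P_1$, so that $\cK=\{k\in\R^3:\sum_e\sigma_ek_e=0\}$.

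Each $k\in\cK$ has the form $\jump{\bar p}/\sigma$, with $\bar p$ constant in each phase. The force $f=\jump{\bar p}$ is balanced by constant pressures or potentials. Hence
\begin{equation}\label{ker}
\ell\,\cK\subset\ker\bM(z)\qquad\text{whenever $\Delta(z)=0$.}
\end{equation}
Since $\bM(z)$ is symmetric, solutions satisfy $\int_\Gamma V\jump{{\bf 1}_{\Omega_j}}\,dS=0$, and so they preserve the enclosed areas. Let $L_e$ be the length of $\Gamma_e$, and let $\cE:=\sum_e\sigma_eL_e$. Integrating \eqref{Q} and using \eqref{Y}, we find that
\begin{equation}\label{EI}
\frac{d\cE}{dt}=-\cD,\qquad \cD:=\langle\bM(z)\theta',\theta'\rangle .
\end{equation}

We begin with circular arcs. Let $2R:=|P_1-P_0|$, and let $A_e$ be the signed area between $\Gamma_e$ and the chord. The enclosed areas are differences of the $A_e$. A circular arc from $P_0$ to $P_1$ with total turning $2\omega$, $|\omega|<\pi$, has curvature $\sin\omega/R$, length $2R\omega/\sin\omega$, and signed area $A=R^2S(\omega)$, where
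\[
S(\omega):=\frac{\omega-\sin\omega\cos\omega}{\sin^2\omega},\qquad S'=2-2S\cot\omega=\frac{2(1-\omega\cot\omega)}{\sin^2\omega}>0 .
\]
Its length is thus a smooth function $L(R,A)$. For three such arcs, Young's law at either junction says that
\begin{equation}\label{YC}
\sum_e\sigma_e\cos\omega_e=\sum_e\sigma_e\sin\omega_e=0 .
\end{equation}
In particular their curvatures lie in $\cK$. By \eqref{ker}, standard double bubbles are therefore stationary solutions.

\begin{lemma}\label{L:4}
Given $A\in\R^3$, let $G_A(R,y):=\sum_e\sigma_eL(R,A_e+y)$. The critical points of $G_A$ are the configurations which satisfy \eqref{YC}. The Hessian of $G_{A^*}$ at $(R^*,0)$ is positive definite.
\end{lemma}
\begin{proof}
Differentiation gives $\p_AL=\sin\omega/R$ and $\p_RL=2\cos\omega$, which proves the first claim. Differentiating again, we get
\[
\p_A^2L=\frac{\cos\omega}{R^3S'},\qquad\p_A\p_RL=-\frac{2\sin\omega}{R^2S'},\qquad\p_R^2L=\frac{4S\sin\omega}{RS'} .
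\]
The function $W:=S/(S'\sin\omega)$ is smooth and positive on $(-\pi,\pi)$, and $1/S'=1/2+W\cos\omega$. For the increments $\delta A=Rv_1$ and $\delta R=v_2$, the Hessian of $L$ thus equals
\[
R^{-1}\Big[W(\omega)(v_1\cos\omega-2v_2\sin\omega)^2+\tfrac12v_1^2\cos\omega-2v_1v_2\sin\omega\Big].
\]
When we sum over the arcs with weights $\sigma_e$, the last two terms cancel by \eqref{YC}. The remaining sum is positive definite, because the three tangents are not parallel.
\end{proof}

By the implicit function theorem, for $A$ near $A^*$ the function $G_A$ has exactly one critical point near $(R^*,0)$. This point depends smoothly on $A$, and it minimizes $G_A$ in a fixed neighborhood of $(R^*,0)$. The minimum $\overline\cE$ depends only on the enclosed areas.

\begin{lemma}\label{L:5}
Let $z\in\E_1$ with $\Delta(z)=0$ be close to $z_*$ in $\E_\beta$. Then there is a standard double bubble $\overline X$, close to $X^*$ and with the same enclosed areas as $X$, such that
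\[
\|X-\overline X\|_{H^1}^2\leq C\cD\qquad\text{and}\qquad 0\leq\cE-\overline\cE\leq C\cD .
\]
\end{lemma}
\begin{proof}
Write $\theta'=\ell k+h$, with $k\in\cK$ and $\langle h,\cK\rangle=0$. By Lemma~\ref{L:3}~$(ii)$, $\bM(z_*)$ is coercive on the space of such $h$. By continuity, so is $\bM(z)$. In view of \eqref{ker},
\[
\varsigma:=\|h\|_{\cY_{-1}}\leq C\cD^{1/2}.
\]
Moreover, $\varsigma$ is small, since $h=0$ at $z_*$.

Put $\omega_e:=k_eL_e/2$. The function $\theta-\theta^*$ satisfies (C), so $\langle\theta'-(\theta^*)',\cK\rangle=0$. Hence $\omega-\omega^*$ is orthogonal to $\cK$, which means that $\omega_e-\omega^*_e$ does not depend on $e$. Thus \eqref{YC} holds, and the circular arcs from $P_0$ to $P_1$ with turnings $2\omega_e$ form a standard double bubble $X^\circ$.

For suitable constants $\bar\theta_e$ we have
\[
\Big\|\theta_e-\bar\theta_e-k_e\Big(\int_0^x\ell_e\,dy-\frac{L_e}2\Big)\Big\|_{L_2}\leq C\varsigma,
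\]
because the derivative of this function is $h_e$ and $H^1_0\subset\cY_1$. Integrating $\ell_e\tau_e$, we obtain
\[
P_1-P_0=L_e\frac{\sin\omega_e}{\omega_e}e^{i\bar\theta_e}+O(\varsigma).
\]
So $L_e$ and $\bar\theta_e$ differ by $O(\varsigma)$ from the corresponding quantities of $X^\circ$. It follows that $\|X-X^\circ\|_{H^1}+|A-A^\circ|\leq C\varsigma$.

The critical point of $G_{A^\circ}$ is $(R,0)$, so that of $G_A$ lies within $C\varsigma$ of $(R,0)$. Let $\overline X$ be the associated double bubble whose chord has the same midpoint and direction as that of $X$. It encloses the same areas as $X$, and $\|X-\overline X\|_{H^1}\leq C\varsigma$.

Circular arcs minimize length for a given chord and signed area. Hence $\cE\geq G_A(R,0)\geq\overline\cE$. For the upper bound, consider the functional $\cE-\sum_e\sigma_e\overline\kappa_eA_e$ on parametrizations which satisfy (C). Since $\overline\kappa\in\cK$, the sum depends only on the enclosed areas, so it takes the same value at $X$ and at $\overline X$. The first variation of the functional vanishes at $\overline X$. The $A_e$ are bounded quadratic forms on $H^1$, and
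\[
|X'|\leq|\overline X'|+\overline\tau\cdot(X-\overline X)'+\frac{|(X-\overline X)'|^2}{2|\overline X'|}.
\]
Therefore $\cE-\overline\cE\leq C\|X-\overline X\|_{H^1}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
Let $\E_\alpha=\F_{s-1}$. Let the ball $\mathcal U$ and the time $T$ be given by Theorem~\ref{T:A} at $z_*$. Let $\mathcal U'\subset\mathcal U$ be a concentric ball which is so small that Lemma~\ref{L:5} applies in it and produces double bubbles in $\mathcal U$. Denote by $t^*$ the supremum of the times up to which $z$ exists and stays in $\mathcal U'$.

Since $z_*$ is stationary, we have $\|z(t)-z_*\|_{\E_\alpha}\leq C\delta$ on $[0,2T]$ if $\delta$ is small. The areas are preserved, so $\overline\cE$ is constant in time. By \eqref{EI} and Lemma~\ref{L:5},
\[
0\leq\cE(t)-\overline\cE\leq C\delta e^{-ct}\qquad\text{for $t<t^*$.}
\]
For each $n\geq2$ with $(n+1)T/2<t^*$ there is thus $t_n\in[nT/2,(n+1)T/2]$ such that $\cD(t_n)\leq C\delta e^{-ct_n}$. Let $\overline z_n$ be the coordinates of the double bubble associated with $z(t_n)$ by Lemma~\ref{L:5}.

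The points $\overline z_n$ are bounded in $\E_1$. So are the points $z(t_n)$, because $z(t_n-T)\in\mathcal U$. Interpolating between $\F_0$ and $\E_1$, we find $\eta>0$ such that $\|z(t_n)-\overline z_n\|_{\E_\alpha}\leq C(\delta e^{-ct_n})^\eta$. As $\overline z_n$ is stationary, the Lipschitz dependence on the data gives
\begin{equation}\label{last}
\|z(t)-\overline z_n\|_{\E_\alpha}\leq C(\delta e^{-ct_n})^\eta\qquad\text{for $t\in[t_n,t_n+T]$.}
\end{equation}
Consecutive intervals overlap, and together with $[0,2T]$ they cover $[0,t^*)$. Summing \eqref{last}, we get $\|z(t)-z_*\|_{\E_\alpha}\leq C\delta^\eta$ on $[0,t^*)$. For small $\delta$ this forces $t^*=\infty$. By \eqref{last}, the $\overline z_n$ converge to a standard double bubble with the prescribed areas, and $z(t)$ converges to it at an exponential rate.
\end{proof}

\appendix
\section{Two abstract results}\label{S:A}

We use \v{S}ne\u{\i}berg's theorem \cite{Sn74} in the quantitative form of \cite[Theorem A.1]{ABES}.

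\begin{thm}\label{T:S}
Let $(Z_q)$ and $(\widetilde Z_q)$, $|q|\leq q_0$, be complex interpolation scales of Banach spaces. Suppose that $L\in\kL(Z_q,\widetilde Z_q)$ has norm at most $M$ for $q=\pm q_0$, and has an inverse of norm at most $M$ for $q=0$. Then there are $q_1,M_1>0$, depending only on $M$ and the scales, such that $L$ has an inverse of norm at most $M_1$ for all $|q|\leq q_1$.
\end{thm}

For $B=0$ the next theorem is a local version of Amann's theorem \cite[Section 12]{Am93}. The new feature is that $B(z)$ is not defined on $\E_0$, so the right-hand side of \eqref{QP} is not defined on $\E_1$. The missing regularity in space is recovered from regularity in time.

\begin{thm}\label{T:A}
Let $\E_1\hookrightarrow\E_0$ be a dense embedding of Banach spaces, and put $\E_\theta:=[\E_0,\E_1]_\theta$. Let $0\leq\gamma<\gamma'\leq\beta<\alpha<1$ satisfy $\gamma(1-\gamma)<1-\beta$. Let $\Phi$, $\Psi$, $B$, $F$ be real-analytic maps from an open set $\cO\subset\E_\beta$ into $\kL(\E_1,\E_0)$, $\E_0$, $\kL(\E_\gamma,\E_{\gamma'})$, $\E_{\gamma'}$, respectively. Assume that $z_*\in\cO\cap\E_\alpha$ and $-\Phi(z_*)\in\kH(\E_1,\E_0)$.

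Then there are $T>0$ and a ball $\mathcal U\subset\E_\alpha$ centered at $z_*$ such that, for each $z_0\in\mathcal U$, the problem
\begin{equation}\label{QP}
\dot z=Y+B(z)Y+F(z),\qquad Y=\Phi(z)z+\Psi(z),\qquad z(0)=z_0,
\end{equation}
has a solution with
\[
z\in{\rm C}([0,T],\E_\alpha)\cap{\rm C}((0,T],\E_1)\cap{\rm C}^1((0,T],\E_\gamma),\qquad Y\in{\rm C}((0,T],\E_\gamma).
\]
It is unique in this class, also on shorter intervals. The maps $z_0\mapsto z\in{\rm C}([0,T],\E_\alpha)$ and $z_0\mapsto z(t)\in\E_1$, $t\in(0,T]$, are real-analytic and Lipschitz continuous on $\mathcal U$.
\end{thm}
\begin{proof}
Let $A:=\Phi(z_*)$ and $\eta':=(1-\beta)/(1-\gamma)$, and fix $\eta$ with $\gamma<\eta<\min\{\gamma',\eta'\}$. We may assume that $-\Phi(z)\in\kH(\E_1,\E_0)$ for all $z\in\cO$. We complexify all spaces, and extend the four maps as bounded holomorphic maps to a ball around $z_*$ in $\E_\beta$. Constants below do not depend on $T\leq1$. We write $\|\cdot\|_\theta$ for the norm of $\E_\theta$, and set
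\[
[v]_{\omega,E}:=\sup_{0<t\leq T}t^\omega\|v(t)\|_E+\sup_{t/2\leq t'<t\leq T}t^{\omega+\eta}\frac{\|v(t)-v(t')\|_E}{(t-t')^\eta}.
\]
Let $\mathbb G_T$ be the Banach space of pairs $g=(g_1,g_2)\in{\rm C}((0,T],\E_0\times\E_{\gamma'})$ with
\[
\|g\|:=[g_1]_{1-\alpha,\E_0}+\sup_{0<t\leq T}t^{1-\alpha+\gamma'}\|g_2(t)\|_{\gamma'}<\infty .
\]

\emph{Step 1: A linear estimate.} Let $K$ denote convolution with $e^{tA}$ on $(0,t)$. Put
\[
z:=e^{tA}z_0+Kg_1+Kg_2,\qquad Y:=Az+g_1 .
\]
We claim that
\begin{equation}\label{LIN}
[z]_{1-\alpha,\E_1}+[z-z_0]_{\beta-\alpha,\E_\beta}+\sup_{0<t\leq T}\big(\|z\|_\alpha+t^{1-\alpha+\gamma}\|Y\|_\gamma\big)\leq C\big(\|z_0\|_\alpha+\|g\|\big).
\end{equation}
We may assume that $\|g\|\leq1$. We use the standard bounds
\begin{equation}\label{SG}
\|A^je^{tA}\|_{\kL(\E_\theta,\E_{\theta'})}\leq Ct^{\theta-\theta'-j}\qquad\text{for $j\in\{0,1\}$ and $\theta\leq\theta'+j$.}
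\end{equation}
They give the estimate for $e^{tA}z_0$ directly.

Consider $Kg_2$, and let $\theta\in\{\beta,\alpha,1\}$. By \eqref{SG},
\[
\|e^{(t+h)A}-e^{tA}\|_{\kL(\E_{\gamma'},\E_\theta)}\leq Ch^\eta t^{\gamma'-\theta-\eta}.
\]
The kernels $t^{\gamma'-\theta}$, $t^{\gamma'-\theta-\eta}$, and $t^{\gamma'-\gamma-1}$ are integrable, since $\gamma<\eta<\gamma'$. Convolving them with $t^{\alpha-1-\gamma'}$, we obtain $\|Kg_2\|_\theta\leq Ct^{\alpha-\theta}$ and $\|AKg_2\|_\gamma\leq Ct^{\alpha-1-\gamma}$. For $h=t-t'\leq t/2$ we also obtain
\[
\|Kg_2(t)-Kg_2(t')\|_\theta\leq Ch^\eta t^{\alpha-\theta-\eta}+Ch^{1+\gamma'-\theta}t^{\alpha-1-\gamma'}\leq Ch^\eta t^{\alpha-\theta-\eta}.
\]

Now let $v:=Kg_1$, whose contribution to $Y$ is $\dot v$. The bound $\|v\|_\alpha\leq C$ follows from \eqref{SG}. Fix $t$. With a cutoff function, write $g_1=g'+g''$, where $g'$ is supported in $(0,t/4]$ and $g''$ vanishes on $(0,t/8]$. On $[t/2,t]$, \eqref{SG} gives $\|\p_t^jKg'\|_\theta\leq Ct^{\alpha-j-\theta}$ for $j\in\{0,1\}$ and $\theta\in[0,1]$.

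The norm of $g''$ in ${\rm C}^\eta([0,t],\E_0)$ is at most $Ct^{\alpha-1-\eta}$. By maximal H\"older regularity \cite[Theorem 4.3.1]{L95}, the same bound holds for $Kg''$ in ${\rm C}^\eta([0,t],\E_1)$, and for $\p_tKg''$ in both ${\rm C}^\eta([0,t],\E_0)$ and the supremum norm of $(\E_0,\E_1)_{\eta,\infty}$. These functions vanish at time $0$. Hence
\[
\|Kg''\|_1+\|\p_tKg''\|_0\leq Ct^{\alpha-1},
\]
and interpolation gives $\|\p_tKg''\|_\gamma\leq Ct^{\alpha-1-\gamma}$, as $\gamma<\eta$. We have thus bounded $[v]_{1-\alpha,\E_1}$, $[v]_{-\alpha,\E_0}$, and $t^{1-\alpha+\gamma}\|\dot v\|_\gamma$. Interpolating the first two bounds controls $[v]_{\beta-\alpha,\E_\beta}$, and \eqref{LIN} is proved.

The same estimates show that $Y\in{\rm C}((0,T],\E_\gamma)$ and that $\dot z=Y+g_2$ on $(0,T]$.

\emph{Step 2: Existence.} Let $\|z_0-z_*\|_\alpha<\varrho$ and $\|g\|<2$. With $z$ and $Y$ as in Step~1, define
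\[
\mathcal F(g,z_0):=\big((\Phi(z)-A)z+\Psi(z),\ B(z)Y+F(z)\big).
\]
By \eqref{LIN}, this map is well defined for small $\varrho$ and $T$, and $[\Phi(z)-A]_{0,\kL(\E_1,\E_0)}\leq C(\varrho+T^{\alpha-\beta})$. Using \eqref{LIN} again, we get
\[
\|\mathcal F(g,z_0)\|\leq C\big(\varrho+T^{\alpha-\beta}+T^{1-\alpha}+T^{\gamma'-\gamma}\big)\leq1/2
\]
for small $\varrho$ and $T$. The map $\mathcal F$ is bounded and its values at each time are holomorphic in $(g,z_0)$, so $\mathcal F$ is holomorphic. By Cauchy's estimate, $\mathcal F(\cdot,z_0)$ is a contraction on the closed unit ball of $\mathbb G_T$. The same is true for every smaller $T$. The fixed point is holomorphic in $z_0$ and real for real $z_0$, and it yields a solution $z(\cdot;z_0)$ to \eqref{QP}.

To prove continuity at $t=0$, note that $\dot z-\Phi(z_0)z$ is the sum of a term of size $O(t^{2\alpha-\beta-1}+1)$ in $\E_0$ and a term of size $O(t^{\alpha-1-\gamma})$ in $\E_{\gamma'}$. By \eqref{SG} for $\Phi(z_0)$, the difference $z(t)-e^{t\Phi(z_0)}z_0$ tends to $0$ in $\E_\alpha$.

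Analyticity in $z_0$ follows from \eqref{LIN}, and Lipschitz continuity on a smaller ball follows from Cauchy's estimate. We choose $\mathcal U$ and $T$ so small that $\|z(t;z_0)-z_*\|_\alpha<\varrho$ for all $z_0\in\mathcal U$ and $t\leq T$.

\emph{Step 3: Uniqueness.} Let $z$ be any solution in the stated class, and let $t_0>0$ satisfy $\|z(t_0)-z_*\|_\alpha<\varrho$. We claim that $\widetilde z:=z(t_0+\cdot)$ agrees with $z(\cdot;z(t_0))$ on some interval $[0,T']$.

The function $\widetilde z$ is continuous in $\E_1$ and ${\rm C}^1$ in $\E_\gamma$, so it is $\eta'$-H\"older continuous in $\E_\beta$. Thus $[\Phi(\widetilde z)-A]_{0,\kL(\E_1,\E_0)}\leq C\varrho+o(1)$ as $T'\to0$. Let $g_2:=B(\widetilde z)\widetilde Y+F(\widetilde z)$, which is bounded in $\E_{\gamma'}$. By \eqref{LIN}, if $\varrho$ was chosen small enough, the affine equation
\[
g_1=(\Phi(\widetilde z)-A)\zeta+\Psi(\widetilde z),\qquad \zeta:=e^{tA}z(t_0)+Kg_1+Kg_2,
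\]
has for small $T'$ a solution with $\|(g_1,g_2)\|\leq1$ in $\mathbb G_{T'}$. The difference $v:=\zeta-\widetilde z$ solves $\dot v=\Phi(\widetilde z)v$ with $v(0)=0$. This linear parabolic problem has H\"older continuous coefficients, so $v=0$ by \cite[Theorem II.1.2.1]{Am95}. Hence $(g_1,g_2)$ is the fixed point from Step~2, and the claim follows.

In particular, two solutions which agree at a positive time continue to agree as long as one of them stays in the ball of radius $\varrho$. If $z(0)=z_0\in\mathcal U$, we conclude that $z(t_0+t)=z(t;z(t_0))$ for all small $t_0>0$ and all admissible $t$. Letting $t_0\to0$ gives $z=z(\cdot;z_0)$.
\end{proof}

\end{document}
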